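\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\A}{{\bf A}}
\newcommand{\e}{{\bf e}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\ex}{{\rm ex}}
\newcommand{\dv}{{\rm div}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lem]{Remark}

\begin{document}
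\title{Ogg's conjecture in higher weight and the $K$-groups of $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k\geq 4$ be even, and let $p$ be a prime such that $p-1$ divides neither $k$ nor $k-2$. For every level $N$, we prove that the rational $p$-primary torsion of the weight $k$ analogue of $J_0(N)$ is cuspidal up to a group killed by the order of $K_{2k-4}(\Z[1/N])$. It is entirely cuspidal if $p\nmid N$ and $p^2-p>k-2$. Conversely, if $p$ divides that order and $k$ is large, then there are rational torsion points that are not cuspidal. In level one, cuspidality in all these weights is equivalent to Vandiver's conjecture for~$p$.
\end{abstract}

\section{Introduction}

Let $N$ be a positive integer, $k\geq2$ an even integer, and $p$ a prime. Let $Y_0(N)$ be the moduli stack over $\Q$ of elliptic curves with a cyclic subgroup of order $N$, and let $T$ be the $p$-adic Tate module of the universal curve. Put
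\[
H^1=H^1\bigl(Y_0(N)_\Qbar,\ (\Sym^{k-2}T)(1)\bigr),
\]
and let $H^1_!\subseteq H^1$ be the image of the cohomology with compact support. The group
\[
J_k(N)=H^1_!\otimes\Q_p/\Z_p
\]
is the $p$-primary torsion of the complex torus attached to the cusp forms of weight $k$ on $\Gamma_0(N)$. It carries an action of $G={\rm Gal}(\Qbar/\Q)$, and we call the fixed points {\em rational}. The Hecke operators give a $G$-stable decomposition $H^1\otimes\Q_p=(H^1_!\otimes\Q_p)\oplus{\rm Eis}$. Projection to the first summand maps $H^1$ onto a finite subgroup $C_k(N)$ of $J_k(N)$, the {\em cuspidal subgroup}. For $k=2$ these are the $p$-primary parts of the torsion of $J_0(N)$ and of its usual cuspidal subgroup.

When $k=2$, the generalized Ogg conjecture says that every rational torsion point is cuspidal. Mazur~\cite{mazur} proved it for prime $N$. For square free $N$, Agashe~\cite{agashe} showed that a prime not dividing $6N$ that divides the order of the rational torsion of an elliptic curve of conductor $N$ also divides the order of the cuspidal subgroup. Ohta~\cite{ohta} and Yoo~\cite{yoo} then obtained the conjecture at most primes. A proof for all $N$ and $p$ has recently been given by Najman, Nie, Wei, Zhu and Zou~\cite{nnwzz}, who also report an announcement by Laurent.

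We consider the same question for $k>2$. It turns out that there is an obstruction, namely the finite group $K_{2k-4}(\Z[1/N])$, whose order is
\begin{equation}\label{eq:order}
\#K_{2k-4}(\Z[1/N])=\#K_{2k-4}(\Z)\cdot\prod_{\ell\mid N}(\ell^{k-2}-1).
\end{equation}

\begin{thm}\label{thm:main}
Let $N$ be any positive integer, let $k\geq4$ be even, and suppose that $p-1$ divides neither $k$ nor $k-2$. Put $Q=J_k(N)^G/C_k(N)^G$.\\
(i) The group $Q$ is annihilated by the order of $K_{2k-4}(\Z[1/N])$.\\
(ii) If $p\nmid N$ and $p^2-p>k-2$, then $Q=0$.\\
(iii) If $p$ divides the order of $K_{2k-4}(\Z[1/N])$, then
\[
\dim_{\F_p}Q[p]\ \geq\ \Bigl\lfloor\frac{k}{p^3-p}\Bigr\rfloor-c(N),
\]
where $c(N)$ is the number of cusps of $X_0(N)$.
\end{thm}

The hypothesis of (iii) depends only on $k$ modulo $p-1$. So (i) and (iii) together decide exactly when the analogue of Ogg's conjecture holds throughout a residue class of weights. In level one the answer is a classical condition:

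\begin{cor}\label{cor:vandiver}
For a prime $p\geq7$, the following are equivalent.\\
(a) Vandiver's conjecture holds for $p$, i.e., $p$ does not divide the class number of $\Q(\mu_p)^+$.\\
(b) Every rational point of $J_k(1)$ is cuspidal, for every even $k\geq4$ such that $p-1$ divides neither $k$ nor $k-2$.
\end{cor}

Both statements are proved in Section~\ref{sec:proof}. The main step is to determine all the Galois invariant torsion classes on the open curve (Corollary~\ref{cor:inv}). They come from Siegel units, and they are indexed by the torsion coefficients that are fixed by the stabilizer of a vector in $\GL_2(\Z_p)$. When $p$ is small compared with $k$, or divides $N$, there can be many more of these than there are Eisenstein series. For one of the extra classes to come from a rational point of $J_k(N)$, its constant terms at the cusps must vanish. These constant terms are cyclotomic units, and this is how $K$-theory enters.

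For a given $k$, our hypothesis excludes finitely many primes, always including $2$, $3$ and $5$, and we prove nothing about those. We also do not determine $Q$ exactly when it is nonzero. On the other hand, (i) and (iii) allow any power of $p$ to divide $N$. For $p>k$, part (ii) is close in spirit to the study of Eisenstein congruences in weight $k$ by Harder and Pink~\cite{hp} and Kurihara~\cite{kurihara}. For small $p$, Deng~\cite{deng} used Dickson invariants to produce torsion classes and Eisenstein congruences in level one. We know of no earlier result like (i), (iii) or Corollary~\ref{cor:vandiver}.

As an illustration, statement (b) is true for all $p<2^{31}$, by the verification of (a) in~\cite{hho}. In contrast, $J_{52}(13)$ has a rational point of order $7$ that is not cuspidal (Remark~\ref{rmk:example}).

In Section~\ref{sec:eis} we construct the classes attached to Siegel units and compute their constant terms. In Section~\ref{sec:q} we use $q$-expansions to show that there are no other invariant classes. Section~\ref{sec:proof} combines the two. The hypotheses of Theorem~\ref{thm:main} are in force from now on, and notation is kept from one section to the next.

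\section{Certain Eisenstein classes}\label{sec:eis}

Put $n=k-2$ and write $N=Mp^s$ with $p\nmid M$. Our hypothesis reads
\begin{equation}\label{eq:hyp}
n\not\equiv0,\,-2\pmod{p-1},
\end{equation}
and it forces $p\geq7$. The letter $\ell$ denotes a prime other than $p$. Let $K=\GL_2(\Z_p)$ and $K^p=\prod_{\ell}\GL_2(\Z_\ell)$. Let $K_0(M)\subseteq K^p$ and $K_0(p^s)\subseteq K$ be the subgroups whose lower left entries are divisible by $M$ and by $p^s$ respectively.

Let $\cF$ be the field of modular functions of all levels with Fourier coefficients in $\Q^{\rm ab}$. We view them as functions of an elliptic curve $E$ up to isogeny, together with an isomorphism $\alpha$ from $\A_f^2$ to its rational adelic Tate module. Then $\GL_2(\A_f)$ acts on $\cF$, with open stabilizers, by $(\gamma f)(E,\alpha)=f(E,\alpha\gamma)$. Rational scalars act trivially (see \cite[Ch.~6]{shimura}). We take $q$-expansions on the lattice with basis $\alpha(e_1)=1$, $\alpha(e_2)=\tau$. Write $\e(b)=\exp(2\pi ib)$ for $b\in\Q/\Z=\A_f/\widehat\Z$. Then $u(b)=\mat1b01$ sends $q^\nu$ to $\e(\nu b)q^\nu$. The matrix $t(a)=\mat a001$ sends $q^\nu$ to $q^{\nu/a}$ if $a\in\Q_{>0}$, and it acts on the coefficients by $\zeta\mapsto\zeta^a$ if $a\in\widehat\Z^\times$.

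Let $\cF_M$ be the fixed field of $K_0(M)$. For a positive integer $d$ prime to $p$, let $V_d$ be the element with component $t(\ell^{-\ord_\ell d})$ at each $\ell$ and component $1$ at $p$. It maps $\cF_M$ into $\cF_{Md}$.

For nonzero $v=(b,a)\in(\Q_p/\Z_p)^2$, the Siegel unit $g_v\in\cF^\times$ is a power of $q$ times
\begin{equation}\label{eq:siegel}
\prod_{\nu\geq0,\ \nu\equiv a}\bigl(1-\e(b)q^\nu\bigr)\prod_{\nu>0,\ \nu\equiv-a}\bigl(1-\e(-b)q^\nu\bigr),
\end{equation}
the congruences being modulo $\Z$. Fix an integer $c>1$, prime to $6$, that is a primitive root modulo $p$. By \cite[\S1]{kato}, each elliptic curve carries a canonical function with divisor $c^2(0)-E[c]$, and these functions are compatible with norms under isogenies of degree prime to $c$. The value $\theta_v\in\cF_1^\times$ of this function at $\alpha(v)$ equals $g_v^{c^2}/g_{cv}$ up to a root of unity.

Let $\cS$ be the group of locally constant functions $\phi:\Q_p^2\setminus\{0\}\to\Q_p/\Z_p$ such that $\phi(pv)=\phi(v)$ and $\phi(zv)=z^n\phi(v)$ for $z\in\Z_p^\times$. It is divisible, and $\GL_2(\Q_p)$ acts on it by $(\gamma\phi)(v)=\phi(\gamma^{-1}v)$. Put
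\[
\Theta(\phi)=(c^2-c^{-n})^{-1}\sum_v\theta_v\otimes\phi(v)\ \in\ \cF_1^\times\otimes\Q_p/\Z_p ,
\]
where $v$ runs over the elements of exact order $p^r$ in $(\Q_p/\Z_p)^2$ and $r$ is large. The factor $c^2-c^{-n}$ is a unit by~(\ref{eq:hyp}), and the image of $\Theta(\phi)$ in $\cF^\times\otimes\Q_p/\Z_p$ is $\sum_v g_v\otimes\phi(v)$. Norm compatibility says that the $\theta_v$ define a $\GL_2(\Q_p)$-equivariant distribution on $\Q_p^2\setminus\{0\}$. It is invariant under the scalar $p$, and we have integrated $\phi$ over a fundamental domain for $p^\Z$. Hence $\Theta$ is independent of $r$ and is $\GL_2(\Q_p)$-equivariant. We use the same formula for functions with values in any $p$-primary group.

Let $\pi$ and $\bar\pi$ be the arithmetic and geometric fundamental groups of $Y_0(M)$. There is a surjection $\pi\to K_0(M)\times K$. Its kernel $\pi'$ is the Galois group of the maximal extension $\widetilde\cF$ of $\cF$ that is unramified outside the cusps. Through this surjection every $K$-module is a $\pi$-module, and the Tate twist is the twist by the determinant. Let
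\[
L=\{F:K\to\Sym^n\Z_p^2\ \mid\ F(hg)=hF(g)\ \text{for } h\in K_0(p^s)\},\qquad W=L\otimes\Q_p/\Z_p ,
\]
with $K$ acting by right translation. A scalar $z\in K$ acts on $W$ by $z^n$. The direct image of $\Sym^nT$ on $Y_0(M)$ is the local system $L$, and $H^2$ of the open curve vanishes. Therefore
\[
H:=H^1\otimes\Q_p/\Z_p=H^1(\bar\pi,W(1)).
\]
Let $P=\{\mat1*0*\}\subseteq K$ be the stabilizer of $e_1$, and let $P_0=u(\Z_p)$. For $w\in W^P$, define $\phi_w(p^j\gamma e_1)=\gamma w$ for $j\in\Z$ and $\gamma\in K$. Then $w\mapsto\phi_w$ is an isomorphism from $W^P$ to $(\cS\otimes L)^K$.

For $\gamma\in K^p$, extend the map $f\mapsto(\gamma f)(q)$ to an embedding of $\widetilde\cF$ in the field of Puiseux series over $\Qbar$. This singles out a cusp $\delta_\gamma$ of the universal covering of $Y_0(M)$, whose inertia group acts on $W$ as $P_0$ does. The group $G'={\rm Gal}(\Qbar/\Q^{\rm ab})$ acts on the coefficients. This gives a homomorphism $s_\gamma:G'\to\pi'$ whose image fixes $\delta_\gamma$.

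Finally, let $\chi:G'\to\Z_p$ be the character whose reduction modulo $p^r$ is the Kummer character of
\[
\prod_{z\in(\Z/p^r)^\times}\bigl(1-\e(z/p^r)\bigr)^{z^n}.
\]
Here and below, $\Z_p(1)$ is identified with $\Z_p$ as a group by means of $\e$. The character $\chi$ is the restriction of Soul\'e's cyclotomic element in $H^1(\Z[1/p],\Z_p(n+1))$. This last group is free of rank one, and by the theorem of Mazur and Wiles the index of the cyclotomic element is the order of $H^2(\Z[1/p],\Z_p(n+1))$ (see \cite[\S6]{bk}). By the theorem of Rost and Voevodsky, this $H^2$ is $K_{2n}(\Z)\otimes\Z_p$. For that fact and for~(\ref{eq:order}), see \cite[V.6, VI.8]{weibel}. Since complex conjugation acts by $-1$ on $\F_p(n+1)$,
\begin{equation}\label{eq:res}
H^1(G,\F_p(n+1))\longrightarrow{\rm Hom}(G',\F_p)\quad\text{is injective.}
\end{equation}
So a generator of $H^1(\Z[1/p],\Z_p(n+1))$ restricts to a surjective character of $G'$, and
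\begin{equation}\label{eq:soule}
\chi(G')=h\Z_p,\qquad\text{where } h=\#K_{2n}(\Z).
\end{equation}

\begin{prop}\label{prop:eis}
Let $W'$ be a discrete $p$-primary $K$-module on which each scalar $z$ acts by $z^n$, and let $d$ divide $M$. There is a homomorphism $\kappa_d:W'^P\to H^1(\pi,W'(1))$, functorial in $W'$, with the following properties.\\
(i) The restriction of $\kappa_d(w)$ to $\pi'$ is the Kummer character of $V_d\Theta(\phi_w)$.\\
(ii) If $\gamma\in K^p$ has lower left entry $e$, then $\kappa_d(w)\circ s_\gamma=\gcd(d,e)^{-n}\,\chi\cdot w$.
\end{prop}

\begin{proof}
Let $\pi_r\subseteq\pi$ be the stabilizer of $e_1$ modulo $p^r$. For large $r$, the element $w$ is fixed by $\pi_r$ and killed by $p^r$, so it defines a map of $\pi_r$-modules $\mu_{p^r}\to W'(1)$. Apply this map to the Kummer class of the unit $V_d\theta_{e_1/p^r}$, corestrict to $\pi$, and divide by $c^2-c^{-n}$. By norm compatibility, the result $\kappa_d(w)$ does not depend on $r$. The formula for the restriction of a corestriction gives~(i).

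Powers of $q$, and series over $\Q^{\rm ab}$ with constant term $1$, have roots of all orders that are fixed by $G'$. So $\kappa_d(w)\circ s_\gamma$ is the Kummer character of the leading coefficient of $\gamma V_d\Theta(\phi_w)$. By~(\ref{eq:siegel}), the leading coefficient of $g_{(b,a)}$ is $1-\e(b)$ if $a=0$, and is $1$ otherwise. Hence, for any $\phi$, the leading coefficient of $\Theta(\phi)$ has Kummer character $\chi\cdot\phi(e_1)$.

Now write $\gamma V_d=\beta^{(p)}\gamma'$, where $\gamma'\in K^p$ and $\beta^{(p)}$ is the prime-to-$p$ component of a rational matrix $\beta=\mat y*0{y'}\in\GL_2(\Z_{(p)})$ with $y,y'>0$. The number $y$ generates the intersection of the lattice $\gamma V_d\widehat\Z^2$ with the line through $e_1$, so $y=1/\gcd(d,e)$. On $\cF_1$, the element $\gamma V_d$ acts as $\beta\beta_p^{-1}$, where $\beta_p$ is the component of $\beta$ at $p$. The matrix $\beta$ acts by an affine substitution in $\tau$, which changes leading coefficients only by roots of unity. Since $(\beta_p^{-1}\phi_w)(e_1)=y^nw$, we obtain~(ii).
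\end{proof}

Twisting Siegel units in this way is the usual construction of $p$-adic Eisenstein classes \cite{kato,kings}. That their constant terms are cyclotomic elements is known from \cite{hp,hk}. The point here is to allow every $w\in W^P$, and not only those that lift to characteristic zero.

\section{Some results on $q$-expansions}\label{sec:q}

Let $\cI$ be the subgroup of $(\cF^\times/\Q^{{\rm ab}\times})\otimes\Q_p/\Z_p$ formed by the elements $f\otimes p^{-i}$ such that $p^i$ divides the order of $f$ at every point of the upper half plane. We write it additively. Let $\cI_M$ consist of those $x\in\cI$ that can be written in this way with $f\in\cF_M$, and that satisfy $zx=z^{-n}x$ for all scalars $z\in K$. It is stable under $\GL_2(\Q_p)$, and we now regard $\Theta$ as a map $\cS\to\cI_1$. Our aim is to show that Siegel units account for all of $\cI_M$. Until Corollary~\ref{cor:inv}, the level $M$ may be any positive integer prime to $p$.

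Let $\Lambda$ be the union, over all $j\geq1$, of the groups of power series in $q^{1/j}$ with constant term $1$ and coefficients in $\Z[\mu_j]\otimes\Z_p$. Define $\Lambda'$ in the same way with coefficients in $\Q(\mu_j)\otimes\Q_p$. An element of $\cF$ that is holomorphic on the upper half plane has bounded denominators, and every element of $\cF$ is a quotient of two such. So Weierstrass preparation, at each prime above $p$, gives a unique factorization
\[
f=(\text{constant})\cdot q^\nu\cdot R\cdot\langle f\rangle\qquad(f\in\cF^\times).
\]
Here $\langle f\rangle\in\Lambda$, and $R$ is a quotient of polynomials in some $q^{1/j}$ that have constant term $1$ and all their roots in the open unit disc. Define
\[
\ex:\cI\to\Lambda'/\Lambda,\qquad \ex(f\otimes p^{-i})=\langle f\rangle^{1/p^i}.
\]
By uniqueness of the factorization, this is a homomorphism that commutes with the operators $u(b)$ and $t(a)$.

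\begin{lem}\label{lem:inj}
The map $\ex$ is injective.
\end{lem}

\begin{proof}
Suppose $\ex(f\otimes p^{-i})=0$. After multiplying $f$ by a constant and by the $p^i$-th power of a polynomial in the modular invariant, we may assume that $f$ is holomorphic on the upper half plane and has leading coefficient $1$. Then $g=f^{1/p^i}$ is holomorphic there, meromorphic at the cusps, and invariant under a subgroup of finite index of $\SL_2(\Z)$. Its coefficients lie in the same cyclotomic field as those of $f$.

Factor $f$ as above at an arbitrary finite prime $\lambda$ of that field. The polynomial $R$ is $1$ for almost all $\lambda$. Its roots are zeros of $f$ at Tate curves. The Tate parametrization of a modular curve of full level at least $3$ is \'etale, so these roots have multiplicities divisible by $p^i$, and $R$ is the $p^i$-th power of a polynomial. The unit factor has a $\lambda$-integral $p^i$-th root, by the binomial series if $\lambda\nmid p$ and by assumption if $\lambda\mid p$. Thus $g$ has bounded denominators.

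By the theorem of Calegari, Dimitrov and Tang \cite[Thm.~1.0.1 and Rem.~6.3.1]{cdt}, a holomorphic modular form on a subgroup of finite index whose coefficients lie in a number field and have bounded denominators is a congruence form. Applying this to $g$ times a power of the discriminant form, we find that $g\in\cF$. So $f\otimes p^{-i}=0$.
\end{proof}

\begin{lem}\label{lem:noinv}
If $x\in\cI$ is fixed by $\SL_2(\Q_v)$ for some prime $v$ (possibly $p$), then $x=0$.
\end{lem}

\begin{proof}
The stabilizer of $x$ is open, so it contains the rational matrix ${\rm diag}(v^{-j},v^j)$ for some $j\geq1$. This matrix sends $q$ to $q^{v^{2j}}$. Hence $\ex(x)$ has representatives that are congruent to $1$ modulo arbitrarily high powers of $q$. It follows that every coefficient of any one representative is integral. Now apply Lemma~\ref{lem:inj}.
\end{proof}

Next we define Fourier coefficients. Let ${\rm AH}(y)=\exp(\sum_{j\geq0}y^{p^j}/p^j)$ be the Artin--Hasse series. An element $w$ of $\Lambda'$ is uniquely a product $\prod_{\nu>0}{\rm AH}(c_\nu q^\nu)$, and it lies in $\Lambda$ if and only if all the $c_\nu$ are integral. Let $w_{[m]}$ be the partial product over $\nu\in mp^\Z$. Equivalently, $\log w_{[m]}$ consists of the terms of $\log w$ with exponent in $mp^\Z$. For $x\in\cI_M$ and a positive integer $m$ prime to $p$, put
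\[
a_m(x)=\ex(V_m^{-1}x)_{[1]}\ \in\ \Lambda'/\Lambda .
\]
We write this group additively as well, and we put $a_m(x)=0$ if $m$ is not an integer. The element $a_m(x)$ is obtained from $\ex(x)_{[m]}$ by rescaling $q$ and applying a Galois automorphism. The exponents that occur in $\ex(x)$ lie in $\Z[1/p]$. So by Lemma~\ref{lem:inj}, the $a_m(x)$ determine $x$.

With all matrices taken in $\GL_2(\Q_\ell)$, put
\[
U_\ell=\frac1\ell\sum_{j=0}^{\ell-1}u(j)t(\ell),\qquad S_\ell=\mat\ell00\ell,\qquad w_\ell=\mat01\ell0 .
\]
For integers $m$ we have $a_m(U_\ell x)=a_{m\ell}(x)$ and $a_m(V_\ell x)=a_{m/\ell}(x)$. As usual, $U_\ell$ preserves $\cI_M$ if $\ell\mid M$, and maps it into $\cI_{M/\ell}$ if $\ell^2\mid M$. The operator $w_\ell$ preserves $\cI_M$ if $\ord_\ell M=1$. Since the rational scalar $\ell$ acts trivially, $S_\ell$ acts on $\cF_M$ as the scalar $\ell^{-1}\in K$. Hence $S_\ell=\ell^n$ on $\cI_M$.

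\begin{lem}\label{lem:ES}
If $x\in\cI_M$ and $\ell\nmid M$, then for every positive integer $m$ prime to $p$,
\begin{equation}\label{eq:rec}
\ell\,a_{m\ell}(x)-(1+\ell^{n+1})\,a_m(x)+\ell^n a_{m/\ell}(x)=0 .
\end{equation}
\end{lem}

\begin{proof}
Write $x=f\otimes p^{-i}$, where $f$ is a function on the open modular curve $Z$ over $\Q$ of level $K_0(M)$ and full level $p^r$. The Kummer class of $f$ is a $G$-invariant element of $H^1(Z\otimes_\Q\Qbar,\mu_{p^i})$, and it determines $x$. We may compute this group in characteristic $\ell$. There the Eichler--Shimura relation for $T_\ell=\ell U_\ell+S_\ell V_\ell$ reads $T_\ell={\rm Fr}_*+S_\ell\,{\rm Fr}^*$. Indeed, one of the $\ell+1$ isogenies $E'\to E$ of degree $\ell$ is the Verschiebung, which pulls $\alpha$ back to $\ell^{-1}\alpha^{(\ell)}$, and the others reduce to the Frobenius. On a Galois invariant class with coefficients in $\mu_{p^i}$ we have ${\rm Fr}^*=\ell$ and ${\rm Fr}_*=1$. So $T_\ell x=(1+\ell^{n+1})x$, which is~(\ref{eq:rec}).
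\end{proof}

\begin{lem}\label{lem:siegel}
(i) The map $\Theta:\cS\to\cI_1$ is injective.\\
(ii) Let $u=u(b)$ with $b\in\Q_p$. For every $x\in(u-1)\cI_M$ there is $y\in(u-1)\Theta(\cS)$ with $a_1(y)=a_1(x)$.
\end{lem}

\begin{proof}
(i) The kernel is stable under $\GL_2(\Q_p)$. If it is nonzero, it contains a nonzero element of $\cS[p]$ fixed by the pro-$p$ Iwahori subgroup. This subgroup has two orbits on ${\bf P}^1(\Q_p)$. Its fixed space is therefore spanned by the function $\phi_0$, given on primitive vectors by $\phi_0(v_1,v_2)=v_2^n/p$, and by the translate of $\phi_0$ under $\mat01p0$. For $a\in\Z_p^\times$, the matrix $t(a)$ acts on these two functions by $1$ and by $a^{-n}$. These characters are distinct modulo $p$ by~(\ref{eq:hyp}), so the kernel contains one of the two functions, and hence $\phi_0$. But by~(\ref{eq:siegel}), $\ex(\Theta(\phi_0))$ is represented by
\[
\prod_{p\nmid m}(1-q^m)^{2m^n/p}=1-\tfrac2p\,q+\cdots,
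\]
which is not in $\Lambda$.

(ii) Let $\zeta=\e(b_0)$ be a $p$-power root of unity, and let $i\geq1$. Choose $r\geq i$ with $p^rb_0=0$, and put $v_0=(b_0,p^{-r})$. Define $\phi\in\cS$ on the elements of order $p^r$ of $(\Q_p/\Z_p)^2$ by $\phi(zv_0)=z^n/p^i$ for $z\in\Z_p^\times$, and $\phi=0$ on the others. Consider the factors~(\ref{eq:siegel}) of the $g_{zv_0}$. The only ones whose logarithms involve an exponent in $p^\Z$ are two copies of $1-\zeta q^{1/p^r}$, coming from $z=\pm1$. Hence $a_1(\Theta(\phi))$ is represented by ${\rm AH}(\zeta q^{1/p^r})^{-2/p^i}$. Translating $\phi$ by powers of $t(p)$, we see that $a_1(\Theta(\cS))$ contains the class of ${\rm AH}(\zeta q^{p^j})^{1/p^i}$ for all $\zeta$, all $i$, and all $j\in\Z$.

Now let $x=(u-1)x_0$ with $x_0\in\cI_M$. Then $a_1(x_0)$ is represented by $w^{1/p^i}$, where $w=\prod_{j\geq-r}{\rm AH}(c_jq^{p^j})$ and $c_j\in\Z_p[\mu_{p^r}]$ for some $r$. Choose $j_0$ with $p^{j_0}b\in\Z_p$. The ring $\Z_p[\mu_{p^r}]$ is spanned over $\Z_p$ by roots of unity. So, by repeatedly removing the lowest term, we can write $w=w'w''$, where $w'$ is a finite product of $\Z_p$-powers of series ${\rm AH}(\zeta q^{p^j})$ and $w''$ is a series in $q^{p^{j_0}}$. The operator $u$ fixes $w''$ and commutes with $a_1$. Choose $y_0\in\Theta(\cS)$ such that $a_1(y_0)$ is represented by $w'^{1/p^i}$, and take $y=(u-1)y_0$.
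\end{proof}

\begin{prop}\label{prop:all}
The map $\bigoplus_{d\mid M}\cS\to\cI_M$ that sends $(\phi_d)$ to $\sum_dV_d\Theta(\phi_d)$ is an isomorphism.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:ES}, an element of $\cI_1$ is determined by its coefficient $a_1$. If $d$ is the least index with $\phi_d\neq0$, then the coefficient $a_d$ of the sum is $a_1(\Theta(\phi_d))$, which is nonzero by Lemma~\ref{lem:siegel}(i). So the map is injective. Call its image $\cU$.

Fix $u=u(b)$ with $b\in\Q_p$, and put $\cJ_M=(u-1)\cI_M$. All the operators at primes other than $p$ commute with $u$.

\medskip\noindent{\em Claim:} If $x\in\cJ_M$ and $\ell\mid M$, then (\ref{eq:rec}) holds whenever $\ord_\ell m\geq\ord_\ell M$.

\begin{proof}
By applying a power of $U_\ell$, we reduce to the case $\ord_\ell M=1$. Since $w_\ell^2=\ell^n$ and $p$ is odd, we may assume that $w_\ell x=\epsilon x$ with $\epsilon=\pm\ell^{n/2}$. Write $m=m'\ell^i$ with $\ell\nmid m'$. By Lemma~\ref{lem:ES}, we may assume that every prime factor of $m'$ divides $M$. Let $U_{m'}$ be the corresponding product of operators $U_{\ell'}$, and put
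\[
\Pi=\prod_{\ell'\mid M,\ \ell'\neq\ell}(1-V_{\ell'}U_{\ell'}),\qquad x'=\Pi\,U_{m'}x .
\]
Then $x'\in\cJ_{M'}$ for some $M'$ that has the same prime factors as $M$ and has $\ord_\ell M'=1$. Moreover $w_\ell x'=\epsilon x'$, and $a_{\ell^j}(x')=a_{m'\ell^j}(x)$ for all $j\geq0$.

By Lemma~\ref{lem:siegel}(ii), there is $y\in\cJ_1$ with $a_1(y)=a_1(x')$. Since $w_\ell y=\ell^nV_\ell y$, the element $y'=\Pi(y+\epsilon V_\ell y)$ satisfies $w_\ell y'=\epsilon y'$. Every coefficient of $x'-y'$ of index prime to $\ell$ vanishes. For indices prime to $M$ this follows from Lemma~\ref{lem:ES}, and for the others it follows from the factor $\Pi$.

By Lemma~\ref{lem:inj}, the element $x'-y'$ is therefore fixed by $u(1/\ell)\in\GL_2(\Q_\ell)$. As it is an eigenvector of $w_\ell$, it is also fixed by $w_\ell u(1/\ell)w_\ell^{-1}=\mat1011$. These two matrices topologically generate $\SL_2(\Q_\ell)$, so $x'=y'$ by Lemma~\ref{lem:noinv}. Finally, by Lemma~\ref{lem:ES}, both $y$ and $V_\ell y$ satisfy (\ref{eq:rec}) at the index $\ell^i$ for $i\geq1$. Hence so does $x'$, which gives the claim.
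\end{proof}

Let $x\in\cJ_M$. For $d\mid M$ we have $a_d(x)=a_1(U_dx)$. So we may run through the divisors $d$ of $M$ in increasing order, and use Lemma~\ref{lem:siegel}(ii) to subtract an element of $V_d(u-1)\Theta(\cS)$ that cancels the coefficient $a_d$. What remains lies in $\cJ_M$ and has $a_d=0$ for all $d\mid M$. By Lemma~\ref{lem:ES}, the claim, and induction on the index, all its coefficients vanish. Thus $\cJ_M\subseteq\cU$.

We have shown that $u(\Q_p)$ acts trivially on $\cI_M/\cU$. Hence so does the normal subgroup $\SL_2(\Q_p)$ that it generates. Suppose that this quotient has an element $\bar x$ of order $p$. Since $\cU$ is divisible, $\bar x$ lifts to $\cI_M[p]$.

As a module for $\SL_2(\Z_p)$, the group $\cS[p]$ is coinduced from the character $\mat a*0{a^{-1}}\mapsto a^{-n}$ of the upper triangular subgroup $B$. The diagonal elements of order dividing $p-1$ act on the Frattini quotient of the pro-$p$ radical of $B$ by the characters $1$ and $a^2$. So Shapiro's lemma and~(\ref{eq:hyp}) give
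\[
H^1(\SL_2(\Z_p),\cS[p])=0 .
\]
Therefore $\bar x$ has a lift $x\in\cI_M[p]$ fixed by $\SL_2(\Z_p)$. It also has a lift $x'\in\cI_M[p]$ fixed by the conjugate of this group under $\mat01p0$. The difference $x-x'\in\cU[p]$ is fixed by the Iwahori subgroup of $\SL_2(\Z_p)$. An element of $\cS[p]$ fixed by that subgroup vanishes at $e_1$ and $e_2$ by~(\ref{eq:hyp}), and hence vanishes everywhere. So $x=x'$, and $x$ is fixed by $\SL_2(\Q_p)$. This contradicts Lemma~\ref{lem:noinv}.
\end{proof}

\begin{cor}\label{cor:inv}
The map $\bigoplus_{d\mid M}W^P\to H^G$ that sends $(w_d)$ to the restriction of $\sum_d\kappa_d(w_d)$ to $\bar\pi$ is an isomorphism.
\end{cor}

\begin{proof}
Let $\pi_\infty$ be the kernel of $\pi\to K$, which corresponds to the field $\cF_M$, and put $\bar\pi_\infty=\pi_\infty\cap\bar\pi$. An element of $H^G$ restricts to a $\pi$-invariant element of $H^1(\bar\pi_\infty,\mu_{p^\infty})\otimes L$. The Tate curve splits the surjection $\pi_\infty\to{\rm Gal}(\Qbar/\Q(\mu_{p^\infty}))$, so every $\pi_\infty$-invariant class in $H^1(\bar\pi_\infty,\mu_{p^\infty})$ extends to $\pi_\infty$. By Kummer theory, such a class comes from an element of $\cF_M^\times\otimes\Q_p/\Z_p$ with trivial divisor away from the cusps, and this element is unique modulo constants. We thus get a map
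\[
H^G\longrightarrow(\cI_M\otimes L)^K\cong\bigoplus_{d\mid M}(\cS\otimes L)^K\cong\bigoplus_{d\mid M}W^P,
\]
where the first isomorphism comes from Proposition~\ref{prop:all}. By Proposition~\ref{prop:eis}(i), it is a left inverse of the map in the statement.

It remains to see that this left inverse is injective. An element of its kernel is trivial on $\bar\pi\cap\pi'$. So it lies in $H^1(S,W(1))$, where $S$ is the image of $\bar\pi$ in $K_0(M)\times K$. An element of $\pi$ that maps to the scalar $z\in K$ centralizes $S$, and so it acts on this cohomology group by $z^{n+2}$. By~(\ref{eq:hyp}), the group has no nonzero $G$-invariants.
\end{proof}

The combination of Weierstrass preparation, the unbounded denominators theorem and the Eichler--Shimura relation in Lemmas~\ref{lem:inj} and~\ref{lem:ES} is the method of~\cite{nnwzz}, which builds on an idea of Yin and on~\cite{cln}. The result of \cite[Thm.~1.7]{nnwzz} over cyclotomic fields excludes primes that divide the conductor of the field. That is the case needed here, and we reached it through the action of $\GL_2(\Q_p)$. The proof of the claim adapts the level lowering argument with Atkin--Lehner signs of \cite{agashe,ohta}, which goes back to \cite[Lemma~II.5.9]{mazur}.

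\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Write $J=J_k(N)$ and $C=C_k(N)$. The subscript ``div'' denotes the maximal divisible subgroup. Let $\cE\subseteq H$ be the image of ${\rm Eis}$. It is divisible of corank at most $c(N)$. An element of $H^1_!\otimes\Q_p$ is the projection of an element of $H^1$ exactly when it lies in $H^1+{\rm Eis}$. So $C$ is the inverse image of $\cE$ under the natural map $J\to H$, and
\begin{equation}\label{eq:Q}
Q\hookrightarrow H/\cE .
\end{equation}
By Deligne's theorem, $H^1_!\otimes\Q_p$ is pure of weight $1-k$, so it has no $G$-invariants. Hence $(H^G)_\dv\subseteq\cE$.

We use the standard description of cohomology with compact support by modular symbols. Let $\cC$ be the profinite $\pi$-set of cusps of the universal covering of $Y_0(M)$. Let $\Phi$ be the $\pi$-module of locally constant maps $\cC\to W(1)$. The first cohomology of $W(1)$ with compact support is then
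\[
H_c=(\Phi/W(1))^{\bar\pi},
\]
and the map $H_c\to H$ sends $F\in\Phi$ to the cocycle $\sigma\mapsto\sigma F-F$. The boundary cohomology in degree zero is $\partial=\Phi^{\bar\pi}$. Let $J'$ be the quotient of $H_c$ by the image of $\partial_\dv$.

The group $H^1_!$ is the quotient of $H^1_c(L(1))$ by the image of the integral boundary cohomology in degree zero. So the coefficient sequence gives an exact sequence
\[
0\to J\to J'\to H^2_c(L(1))=L_{\bar\pi} .
\]
An element of $\pi$ above the scalar $z\in K$ acts on $L_{\bar\pi}$ by $z^n$. By~(\ref{eq:hyp}), this group has no $G$-invariants, and therefore
\begin{equation}\label{eq:J}
J^G=J'^G .
\end{equation}

Put $D=W^P/(W^P)_\dv$. For $d\mid M$, put $h_d=h\prod_{\ell\mid d}(\ell^n-1)$, which is the order of $K_{2n}(\Z[1/d])$. We shall show that
\begin{equation}\label{eq:bound}
Q\ \text{ is a subquotient of }\ \bigoplus_{d\mid M}D[h_d].
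\end{equation}

Let $x\in J^G$. By Corollary~\ref{cor:inv}, its image in $H$ is the restriction of $\sum_d\kappa_d(w_d)$ for unique elements $w_d\in W^P$. Let $\xi$ be a cocycle on $\pi$ that represents this sum. Choose $F\in\Phi$ representing $x$, with $\sigma F-F=\xi(\sigma)$ for all $\sigma\in\bar\pi$. Then
\[
o(\sigma)=\sigma F-F-\xi(\sigma)\qquad(\sigma\in\pi)
\]
is a cocycle that vanishes on $\bar\pi$, so it takes values in $\partial$. Since $x$ is rational, its values lie in $\partial_\dv+W(1)^{\bar\pi}$.

Let $e\mid M$ and $\gamma=\mat10e1\in K^p$. An element $\sigma$ of $s_\gamma(G')$ fixes $\delta_\gamma$ and acts trivially on $W(1)$, so $o(\sigma)(\delta_\gamma)=-\xi(\sigma)$. By Proposition~\ref{prop:eis}(ii) and~(\ref{eq:soule}), we conclude that
\begin{equation}\label{eq:cusp}
h\sum_{d\mid M}\gcd(d,e)^{-n}w_d\ \in\ (W^{P_0})_\dv+W^{\SL_2(\Z_p)} .
\end{equation}

Average this relation over the matrices ${\rm diag}(1,z)$ with $z^{p-1}=1$. They fix the left side and preserve both summands on the right. On the second summand, ${\rm diag}(1,z^2)$ acts in the same way as the scalar $z$, that is, by $z^n$. So the averaging kills the second summand, and the left side of~(\ref{eq:cusp}) is a $P$-invariant element of $(W^{P_0})_\dv=L^{P_0}\otimes\Q_p/\Z_p$.

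If $f\in L^{P_0}$ and $g\in K$, then $g^{-1}f(g)$ is fixed by an open subgroup of $P_0$, so it is a multiple of $e_1^n$. Hence $L^{P_0}$ has a basis consisting of the functions $g\mapsto{\bf 1}_O(g)\,ge_1^n$, with $O\in K_0(p^s)\backslash K/P_0$. The group $P$ permutes this basis, so its invariants in $L^{P_0}\otimes\Q_p/\Z_p$ form a divisible group. Thus the left side of~(\ref{eq:cusp}) is zero in $D$.

For $m\mid M$, let $v_m\in D$ be the image of $\sum_{m\mid d\mid M}w_d$. We have the identity
\[
\gcd(d,e)^{-n}=\sum_{m\mid d,\ m\mid e}\psi(m),\qquad\text{where }\ \psi(m)=m^{-n}\prod_{\ell\mid m}(1-\ell^n).
\]
So we have shown that $h\sum_{m\mid e}\psi(m)v_m=0$ for every $e\mid M$. By M\"obius inversion, $h_mv_m=0$ for every $m\mid M$. This gives a homomorphism $x\mapsto(v_m)$ from $J^G$ to $\bigoplus_mD[h_m]$. If all the $v_m$ vanish, then all the $w_d$ lie in $(W^P)_\dv$. In that case $x$ maps into $(H^G)_\dv\subseteq\cE$, so $x\in C$. This proves~(\ref{eq:bound}). Part~(i) follows, since each $h_d$ divides the order of $K_{2n}(\Z[1/N])$.

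For part~(ii), let $p\nmid N$. Then $W[p]$ is the space $\F_p[X,Y]_n$ of forms of degree $n$ in $X=e_1$ and $Y=e_2$. The group $P$ acts by the substitutions $Y\mapsto bX+dY$, and its ring of invariants is
\[
\F_p\bigl[X,\ (Y^p-X^{p-1}Y)^{p-1}\bigr].
\]
If $n<p^2-p$, then $W^P[p]$ is spanned by $X^n$. So $W^P=X^n\otimes\Q_p/\Z_p$ and $D=0$. By~(\ref{eq:bound}), this proves part~(ii).

We turn to part~(iii). Let $a$ be the least nonnegative residue of $n$ modulo $p-1$, so that $2\leq a\leq p-5$. Put $W_0=\F_p[X,Y]_a$. By hypothesis and~(\ref{eq:order}), either $p\mid h$, or there is a prime $\ell\mid M$ with $\ell^n\equiv1\bmod p$. In these two cases respectively, put
\[
\eta=\kappa_1(X^a)\qquad\text{or}\qquad\eta=\kappa_1(X^a)-\kappa_\ell(X^a).
\]
This is a class in $H^1(\pi,W_0(1))$. By Proposition~\ref{prop:eis}(ii) and~(\ref{eq:soule}), we have $\eta\circ s_\gamma=0$ for every $\gamma$.

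Let $\vartheta=XY^p-X^pY$. The Dickson invariants $A_1=\vartheta^{p-1}$ and $A_2=(XY^{p^2}-X^{p^2}Y)/\vartheta$ are algebraically independent and are fixed by $K$. Their degrees are $p^2-1$ and $p^2-p$. Let $\mathcal R$ be the span of the monomials $A_1^iA_2^j$ of degree $n-a$ with $i\geq1$. For $f\in\mathcal R$, multiplication by $f$ is a map of $K$-modules $W_0\to\F_p[X,Y]_n$. The latter space embeds in $W[p]$ by $v\mapsto(g\mapsto gv)$. So we get a class $f\eta$ with coefficients in $W[p](1)$.

We claim that $f\eta$ is trivial on the decomposition group of every cusp. The class is pulled back from level $1$ or $\ell$, so it is enough to check this at that level. There every cusp is conjugate to some $\delta_\gamma$ with $\gamma$ a permutation matrix. For such $\gamma$, the map $s_\gamma$ extends to $G$, which then acts through $t(\Z_p^\times)$ by the cyclotomic character. Up to the central subgroup $\{\pm1\}$, the decomposition group is $I\rtimes G$, where $I$ is procyclic and maps onto $P_0$.

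This decomposition group acts on $W_1=X^{-1}\F_p[X,Y]_{a+1}$, which contains $W_0$. Since $a+1<p$, a generator $u$ of $I$ satisfies
\[
(u-1)W_1=W_0,\qquad W_1^I=\F_pX^a .
\]
By the first equality, the image of $\eta$ in $H^1(I\rtimes G,W_1(1))$ is trivial on $I$. By the second, it is then inflated from $H^1(G,\F_p(n+1))$. It vanishes on $G'$, so it is zero by~(\ref{eq:res}). Now $X$ divides $f$, so multiplication by $f$ extends to a map $W_1\to\F_p[X,Y]_n$. The claim follows.

By Shapiro's lemma, the claim says that a cocycle representing $f\eta$ has the form $\sigma\mapsto\sigma F-F$ on all of $\pi$, for some $F\in\Phi[p]$. This $F$ defines an element of $H_c^G$. By~(\ref{eq:J}), it gives a point $x_f\in J^G[p]$ whose image in $H$ is the restriction of $f\eta$. Under the isomorphism of Corollary~\ref{cor:inv}, that image has component $fX^a$ at $d=1$. So these images form a subspace of $H[p]$ of dimension $\dim\mathcal R$, and~(\ref{eq:Q}) gives
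\[
\dim Q[p]\geq\dim\mathcal R-c(N).
\]
Put $m=(n-a)/(p-1)$. Then $\dim\mathcal R$ is the number of integers $i$ with $1\leq i\leq m/(p+1)$ and $i\equiv m\bmod p$. This is at least $\lfloor m/(p^2+p)\rfloor$, which equals $\lfloor k/(p^3-p)\rfloor$ because $a+2<p-1$. This proves part~(iii), and completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:vandiver}]
Let ${\rm Cl}$ be the $p$-part of the class group of $\Q(\mu_p)$, and let $\omega$ be the Teichm\"uller character. Statement~(a) says that ${\rm Cl}(\omega^j)=0$ for all even $j$. For even $n>0$, the group $K_{2n}(\Z)\otimes\Z_p$ vanishes if and only if ${\rm Cl}(\omega^{-n})$ does (see \cite{kurihara} and \cite[VI.10]{weibel}). So (a) implies (b), by Theorem~\ref{thm:main}(i).

Conversely, suppose that ${\rm Cl}(\omega^j)\neq0$ with $j$ even. Then $j\not\equiv0\bmod(p-1)$. Also $j\not\equiv2\bmod(p-1)$, since otherwise the reflection theorem and Herbrand's theorem would make $p$ divide the numerator of $B_2=1/6$. So a weight $k\equiv2-j\bmod(p-1)$ satisfies our hypothesis. If moreover $k\geq2(p^3-p)$, then Theorem~\ref{thm:main}(iii) shows that (b) fails in weight $k$.
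\end{proof}

\begin{rmk}\label{rmk:example}
If $N$ is square free and prime to $p$, then there is no need to subtract $c(N)$ in part~(iii). In that case all the cusps are rational, so $G$ acts trivially on ${\rm Eis}$ and $\cE=(H^G)_\dv$. For nonzero $f\in\mathcal R$, the form $fX^a$ is divisible by $Y$, so it does not lie in $(W^P)_\dv=X^n\otimes\Q_p/\Z_p$. Hence $x_f$ is not cuspidal. For example, take $p=7$, $N=13$ and $k=52$. Then $13^{50}\equiv1\bmod7$, $a=2$, and $n-a=48$ is the degree of $A_1$. So $x_{A_1}$ is a rational point of order $7$ of $J_{52}(13)$ that lies outside the cuspidal subgroup.
\end{rmk}

\end{document}
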